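# Completeness of the conserved charges of the Toda lattice in thermal equilibrium

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Toda lattice conserves the total stretch and the traces of all powers of its Lax matrix. Generalized hydrodynamics assumes that these charges are complete, so that no other extensive quantity is conserved. We prove this in thermal equilibrium, at every temperature and pressure. The result covers the whole Hilbert space of extensive observables and requires neither locality nor smoothness of the conserved quantity. As a consequence, the Mazur bound is an equality for every local observable, whatever the order of the large-volume and long-time limits. The proof first uses a master symmetry to pass from the Toda flow to the entire Toda hierarchy. It then uses Anderson localization to rerandomize the positions of the Lax eigenvectors while keeping the eigenvalues fixed.

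## 1 Introduction

Conservation laws determine the large-scale behavior of a many-body system. In equilibrium, the long-time average of an extensive observable is its orthogonal projection onto the space of conserved extensive observables. Projecting onto any known list of charges gives the lower bound of Mazur (1969). Doyon (2022) shows, in a general one-dimensional framework, that the full conserved space also governs correlations on the Euler scale. Explicit predictions therefore require identifying this space.

For an interacting model, this identification is difficult. The conserved space is defined inside a Hilbert completion, and its elements need not have local, quasilocal, or differentiable densities. An algebraic classification of local conservation laws cannot exclude such elements. For the Toda lattice, the known charges are the stretch and the Lax traces (Flaschka, 1974). Spohn (2021) conjectures that this list is exhaustive, and its completeness underlies the hydrodynamic theory of Doyon (2019) and Spohn (2020).

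Parts of this theory are now rigorous. Aggarwal (2025a,b) describes the thermal Toda lattice through quasi-particles attached to localized Lax eigenvectors. Aggarwal and Nicoletti (2026a) obtain the fluctuations and two-point functions of the known charges and their currents at sufficiently small pressure, and Aggarwal and Nicoletti (2026b) prove a hydrodynamic limit. These results describe how the known charges evolve, but they do not rule out further ones. Dhar, Kundu and Saito (2021) study saturation of the Mazur bound numerically. Among simpler models, Spohn (1982) treats hard rods, and a recent preprint (arXiv:2612.39992) identifies the conserved space of a free fermion chain.

We prove completeness for the thermal Toda lattice. The paper has three main results.

First, we show that an extensive observable conserved by the Toda flow is conserved by every flow of the Toda hierarchy. The argument commutes a master symmetry through the dynamics, in the spirit of the vector field method of Klainerman (1985).

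Second, we show that such an observable cannot detect a rerandomization of the eigenvector positions. After rerandomization, a local observable becomes linear in the stretch and the spectral counting measure, up to small boundary effects. Completeness follows.

Third, we deduce that time averaging, conditioning on the spectrum and total stretch, and linear projection onto the known charges all agree at the scale of fluctuations.

Our analysis is static apart from the first step. It does not track quasi-particle trajectories or invert a dressing operator, and it needs no restriction on the pressure.

Section 2 defines the model and the conserved space. Section 3 states the main theorem and its consequences. Section 4 develops the rerandomization argument, and Section 5 discusses extensions. The appendices contain the proofs.

## 2 Framework and notation

Each site $j\in\mathbb Z$ carries a momentum $p_j$ and a stretch $r_j$. With $a_j=e^{-r_j/2}$, the Toda equations are
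$$\dot r_j=p_{j+1}-p_j,\qquad \dot p_j=a_{j-1}^2-a_j^2 .$$
In thermal equilibrium the sites are independent, with density proportional to $\exp\{-\beta(p^2/2+e^{-r})-Pr\}$, where $\beta,P>0$. Rescaling $(p,a)$ and time, we take $\beta=1$.

The Lax matrix $L$ is symmetric and tridiagonal, with $L_{jj}=p_j$ and $L_{j,j+1}=a_j$. Let $J_I$ be its restriction to an interval $I$, and put $J_n=J_{[1,n]}$. For a symmetric matrix $M$, define the vector field $X[M]$ by
$$\dot r_j=M_{j+1,j+1}-M_{jj},\qquad \dot p_j=a_{j-1}M_{j-1,j}-a_jM_{j,j+1}.$$
If $M$ commutes with $J_I$, then $X[M]$ acts on $J_I$ as
$$\dot J_I=[B,J_I],\qquad B=(M_--M_+)/2,\tag{1}$$
where $M_-$ and $M_+$ are the strictly lower and upper triangular parts of $M$. The Toda hierarchy consists of the commuting fields $D_n=X[L^n]$, and $D_1$ generates the Toda equations.

A *local* function is a square-integrable function of finitely many sites. Let $\tau$ be the lattice shift. The space $\mathcal H$ of extensive observables is the completion of the local functions, modulo null vectors, under
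$$\langle f,g\rangle=\sum_{j\in\mathbb Z}\operatorname{Cov}(f,\tau^jg).$$
If $v$ depends on $n$ consecutive sites, then
$$\|v\|_{\mathcal H}\le(2n)^{1/2}\operatorname{sd}(v).\tag{2}$$
In particular, smooth compactly supported local functions are dense in $\mathcal H$.

Let $\mathcal A$ consist of the smooth local functions that, together with each of their derivatives, are bounded by polynomials in the $|p_j|$, $|r_j|$ and $a_j$. We call $F\in\mathcal H$ *conserved* if
$$\langle F,D_1u\rangle=0\qquad\text{for all }u\in\mathcal A .$$
This includes every vector fixed by a unitary time evolution on $\mathcal H$ whose generator extends $D_1$. We write $\Lambda(v)=\langle F,v\rangle$, extended linearly to complex $v$. Finally, let
$$\mathcal Q=\overline{\operatorname{span}}\{r_0,\ (L^n)_{00}:n\ge1\},$$
and let $\Pi$ be the orthogonal projection onto $\mathcal Q$.

**Example 1.** The density $L_{00}=p_0$ is the momentum. In $\mathcal H$, the density $(L^2)_{00}/2$ equals the energy $p_0^2/2+a_0^2$.

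We also use the ring of $N$ sites, with the same product law and the same local formulas. For large $N$, the flow of $D_n$ on the ring commutes with rotations and preserves Lebesgue measure, the total stretch and the Lax traces. It therefore preserves the thermal law. Put $\Sigma_Nf=\sum_j\tau^j(f-\mathbb Ef)$, summed over the ring. If $f$ and $g$ each depend on at most $N/4$ consecutive sites, then
$$\langle f,g\rangle=\mathbb E(g\,\Sigma_Nf)=N^{-1}\mathbb E(\Sigma_Nf\,\Sigma_Ng).\tag{3}$$

We write $\|\cdot\|_q$ for the $L^q$ norm. Constants $c,C>0$ may depend on $P$ and on objects that are held fixed. A quantity is *negligible* if it is $O(N^{-k})$ for every $k$.

## 3 Completeness

### 3.1 The conserved space

**Theorem 1.** *For all $\beta,P>0$, a vector $F\in\mathcal H$ is conserved if and only if $F\in\mathcal Q$. Equivalently,*
$$\mathcal H=\mathcal Q\oplus\overline{D_1\mathcal A}.$$

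Theorem 1 says that every local observable is a finite combination of known charges plus a time derivative, up to an arbitrarily small error in $\mathcal H$. The decomposition does not depend on the volume or the time horizon, so it applies to large rings uniformly in time.

### 3.2 Time averaging and conditioning

Let $\Phi_t$ be the Toda flow on the ring. Let $\mathcal I_N$ be the $\sigma$-field generated by the total stretch and the eigenvalues of the periodic Lax matrix.

**Corollary 1.** *For all local $f$ and $g$,*
$$\lim_{\min(N,T)\to\infty}\frac1{NT}\int_0^T\mathbb E\{(\Sigma_Nf\circ\Phi_t)\,\Sigma_Ng\}\,dt=\langle\Pi f,\Pi g\rangle,$$
$$\lim_{N\to\infty}\frac1N\operatorname{Var}\{\mathbb E(\Sigma_Nf\mid\mathcal I_N)\}=\|\Pi f\|_{\mathcal H}^2 .$$

The first identity is the saturation of the Mazur bound. For currents $f$ and $g$, it identifies the Drude weights with the projection formula. The second identity shows that nonlinear functions of the spectrum, including microscopic level spacings, explain no additional variance at leading order.

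### 3.3 From one flow to the hierarchy

The definition of a conserved vector involves only $D_1$. The first step toward Theorem 1 supplies the other flows.

**Proposition 1.** *If $F$ is conserved, then $\Lambda(D_nu)=0$ for all $n\ge1$ and $u\in\mathcal A$.*

The proof uses a vector field $V$ with $[V,D_n]=nD_{n+1}$. Applying $V$ to an observable evolved by $D_n$ for time $T$ produces a term of size $T$ containing $D_{n+1}$. Integration by parts shows that, after suitable averaging, the whole expression is $o(T)$.

## 4 Rerandomization in spectral coordinates

### 4.1 Spectral coordinates

Consider the block of variables $(r_0,p_1,r_1,\dots,p_N,r_N)$. Let $\lambda_1<\dots<\lambda_N$ be the eigenvalues of $J_N$, with unit eigenvectors $\psi_i$. Define
$$x_i=-\log\{a_0^2\psi_i(1)^2\},\qquad S=\sum_{j=0}^Nr_j,\qquad b_i=S+2\sum_{k\ne i}\log|\lambda_i-\lambda_k| .$$
Then $(\lambda,x,S)$ are global smooth coordinates on the block (Moser, 1975). The identity $|\psi_i(1)\psi_i(N)|=a_1\cdots a_{N-1}/\prod_{k\ne i}|\lambda_i-\lambda_k|$ gives
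$$a_0^2\psi_i(1)^2=e^{-x_i},\qquad a_N^2\psi_i(N)^2=e^{-(b_i-x_i)}.\tag{4}$$

Take $M=\psi_i\psi_i^\top$, extended by zero. By (1), $X[M]$ fixes $\lambda$ and gives $\dot\psi_k(1)=-\frac12(\delta_{ik}-M_{11})\psi_k(1)$. It also fixes $S$, and $\dot r_0=M_{11}$. Hence
$$X[\psi_i\psi_i^\top]=\partial_{x_i}.\tag{5}$$
This field is Hamiltonian, with Hamiltonian $\lambda_i$, so it preserves Lebesgue measure on the block. The thermal density is proportional to $\exp(-\sum_i\lambda_i^2/2-PS-a_0^2-a_N^2)$. Therefore, given $(\lambda,S)$, the $x_i$ are independent with densities proportional to
$$\exp\{-e^{-x}-e^{-(b_i-x)}\}.\tag{6}$$
We view $x_i$ as the position of the $i$th eigenvector in an interval of length $b_i$.

### 4.2 Invariance under rerandomization

Fix an integer $\kappa\ge5$. For an integer $\ell\to\infty$, set
$$N=\ell^\kappa,\qquad A=\ell^{1/4},\qquad m=\lceil\ell^{1/2}\rceil .$$
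The block is *regular* if
$$\min_i(\lambda_{i+1}-\lambda_i)\ge N^{-20},\qquad\max_i|\lambda_i|\le N,\qquad c_0N\le b_i\le N^2\ \text{ for all }i,$$
where $c_0>0$ is a small constant. A $C^1$ function of $(\lambda,x,S)$ is *tame* if it and its first partial derivatives are bounded by a fixed power of $N$. Appendix B provides a tame cutoff $\chi(\lambda,S)\in[0,1]$ that is supported on regular blocks and has $\mathbb P(\chi\ne1)=O(N^{-10})$.

Let $\theta$ be smooth and nondecreasing, equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$. On regular blocks, put
$$\theta_i(x)=\theta(x-A)\,\theta(b_i-x-A),\qquad Z_i=\int\theta_i=b_i+O(A).$$
Independently for each $i$, with probability $\theta_i(x_i)$, replace $x_i$ by a draw from the density $\theta_i/Z_i$. Write $K=K_1\cdots K_N$ for the resulting Markov operator.

**Proposition 2.** *Let $F$ be conserved.*

*(a) If $v$ is tame and vanishes unless the block is regular and $A\le x_i\le b_i-A$, then $\Lambda(\partial_{x_i}v)$ is negligible, uniformly in $i$.*

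*(b) If $u$ is tame, then $\Lambda\{\chi(Ku-u)\}$ is negligible.*

By (4), an eigenvector with $A\le x_i\le b_i-A$ is almost decoupled from the exterior of the block. A superposition of the hierarchy flows, concentrated near $\lambda_i$, then moves $x_i$ alone. Proposition 2 makes this precise with errors that can be summed over all eigenvalues.

### 4.3 Linearization

Write $\tilde O(y)$ for a quantity bounded by $C\ell^{C_0}y$, where the exponent $C_0$ **does not depend on $\kappa$**. Let $\rho$ be the mean of $N^{-1}\sum_i\delta_{\lambda_i}$, and define
$$\sigma=\frac1N\sum_i\delta_{\lambda_i}-\rho,\qquad\hat\sigma(t)=\int e^{\mathrm it\lambda}\,d\sigma,\qquad\bar s=\frac{S-\mathbb ES}N .$$
A *linear term* is a variable $\alpha_0\bar s+\int\alpha(t)\hat\sigma(t)\,dt$ whose deterministic coefficients satisfy $|\alpha_0|+\int|\alpha(t)|\log(2+|t|)\,dt=\tilde O(1)$.

**Proposition 3.** *Let $g$ be a smooth compactly supported local function. There is a tame $u$, with $|u|\le\|g\|_\infty$, such that the following hold.*

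*(a) $\|u-g\|_{\mathcal H}\to0$ and $\operatorname{sd}(u)\le C\ell^{-1/2}$.*

*(b) In $L^2$,*
$$\chi Ku=\Psi_0+\int_{-\ell}^{\ell}\Psi_1(E)\,Y_E\,dE+\tilde O(N^{-1}).$$
*Here $\Psi_0$ and $\Psi_1(E)$ depend only on sites $0,\dots,m$. Uniformly in $E$, $\|\Psi_1(E)\|_\infty=\tilde O(1)$ and $Y_E$ is a linear term.*

*(c) $\operatorname{sd}(\Psi_0)\le C\ell^{-1/2}+\tilde O(N^{-1/2})$.*

Proposition 3 splits the rerandomized observable into three parts. By (2), the boundary part $\Psi_0$ is small in $\mathcal H$ because $m\ll\ell$, and the remainder is small when $\kappa$ is large. The middle part is asymptotically a combination of known charges. Combined with Proposition 2, this gives Theorem 1.

## 5 Discussion

We have shown that the stretch and the Lax traces span all conserved extensive observables of the thermal Toda lattice. The projection used in generalized hydrodynamics is therefore the true ergodic projection.

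Three questions remain outside our results. First, other generalized Gibbs ensembles have dependent sites and would need different localization and concentration estimates. Second, Corollary 1 concerns time averages. It gives neither a rate nor convergence without averaging. Third, other lattices with a master symmetry and a localized Lax matrix, such as the defocusing Ablowitz–Ladik lattice, may admit a similar argument.

## Appendix A. Proof of Proposition 1

Assume that $\Lambda$ vanishes on $D_1\mathcal A,\dots,D_n\mathcal A$. We show that it vanishes on $D_{n+1}\mathcal A$.

**Step 1: the master symmetry.** We use the classical field (see Damianou, 1990)
$$Vp_j=p_j^2+(2j+1)a_j^2-(2j-3)a_{j-1}^2,\qquad Vr_j=2(j-1)p_j-2(j+1)p_{j+1}.$$
Write $V=V^0-2\sum_jjD_{1,j}$, where $V^0$ is translation invariant and $D_{1,j}$ is the component of $D_1$ at site $j$. Then
$$V\tau^k=\tau^k(V-2kD_1),\qquad[V,D_n]=nD_{n+1}.\tag{7}$$

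The first identity is immediate. For the second, consider an open chain $J=J_{[0,R]}$. On it, $V$ is $\dot J=J^2+[B,J]$ with $B_{j,j+1}=-B_{j+1,j}=ja_j$. The first row of $B$ vanishes, so $V$ fixes each $\psi_i(0)$, and $V\lambda_i=\lambda_i^2$. By (1), $D_n$ fixes the eigenvalues and changes $\log\{\psi_i(0)^2/\psi_k(0)^2\}$ at rate $\lambda_k^n-\lambda_i^n$. This proves the commutator identity on the open chain. Locality, the first identity and $[D_1,D_n]=0$ extend it to $\mathbb Z$.

**Step 2: transfer to the ring.** Label the ring by $-N/2<j\le N/2$. Put $T=\lfloor N^{9/10}\rfloor$ and $I=\{|j|\le N/10\}$. For $s,t\in[0,T]$, let $\Phi$ be the time-one map of $sD_1+tD_n$ on the ring. Define
$$\tilde\chi=\theta\big(2-N^{-2}\operatorname{tr}L^{40(n+1)}\big),\qquad Uw=\tilde\chi\cdot(w\circ\Phi).$$
The cutoff is invariant under the flows, and $\mathbb P(\tilde\chi\ne1)$ is negligible by Markov's inequality. For $w\in\mathcal A$, we have $Uw\in\mathcal A$ as a function of $N$ sites.

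On the support of $\tilde\chi$, the components of $D_1$ and $D_n$ have first derivatives $O(N^{1/20})$. They also have bounded range. Iterating the variational equation, as in Marchioro et al. (1978), bounds the Jacobian entries of $\Phi$ between sites at distance $d$ by
$$\sum_{k\ge d/C}(CN^{19/20})^k/k! .$$
This is negligible when $d\ge N/20$. Hence, for fixed $w\in\mathcal A$ and $|k|\le T$, the derivatives of $v=U\tau^kw$ at sites outside $I$ are negligible in every $L^q$.

Fix $\eta>0$ and a smooth compactly supported local $f$ with $\|F-f\|_{\mathcal H}\le\eta$. We claim that, uniformly in $s,t,k$,
$$\big|\mathbb E(\Sigma_Nf\cdot U\tau^kw)-\Lambda(w)\big|\le\eta\|w\|_{\mathcal H}+o(1).\tag{8}$$

Indeed, $\partial_sv$ and $\partial_tv$ are the ring versions of $D_1v$ and $D_nv$. They differ from the versions on $\mathbb Z$ only through derivatives near $\pm N/2$. The induction hypothesis and (2) therefore show that $\Lambda(v)-\Lambda(w)$ is negligible.

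The law of a site is log-concave, so it satisfies a Poincaré inequality. Thus $v$ is negligibly close in $L^2$ to $v_I=\mathbb E(v\mid\text{sites in }I)$. It follows that $\Sigma_Nv_I$ is negligibly close to $(\Sigma_Nw)\circ\Phi$. By (3) and invariance of the measure, $\|v_I\|_{\mathcal H}=\|w\|_{\mathcal H}+o(1)$. Finally, $|\Lambda(v_I)-\mathbb E(v_I\Sigma_Nf)|\le\eta\|v_I\|_{\mathcal H}$, which proves (8).

**Step 3: integration by parts.** Choose a 1-Lipschitz function $\nu$ on the ring with $\nu_j=j$ for $|j|\le N/4$. Put $\tilde V=V^0-2\sum_j\nu_jD_{1,j}$. The divergence of $D_{1,j}$ with respect to the thermal law is
$$(a_j^2-P)p_{j+1}-(a_{j-1}^2-P)p_j .$$
After summation by parts, the divergence $\Delta$ of $\tilde V$ is a centered sum of $N$ finite-range terms with bounded moments. So $\|\Delta\|_4\le CN^{1/2}$.

Fix a centered $g\in\mathcal A$. Let $h$ be the average of $U\tau^kg$ over $s\in[0,T]$ and $|k|\le T$, with $t=T$. The average over $k$ gives $\|h\|_2\le CT^{-1/2}$. The average over $s$ gives $\|D_1h\|_2\le C/T$ on the ring.

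Since $\nu$ is Lipschitz,
$$\tilde V\Sigma_Nf=R_N-2D_1W,\qquad W=\sum_j\nu_j\tau^j(f-\mathbb Ef),$$
where $\|R_N\|_2\le CN$ and $\|W\|_2\le CN^{3/2}$. Integrating by parts, first in $\tilde V$ and then in $D_1$, yields
$$|\mathbb E(\Sigma_Nf\cdot\tilde Vh)|\le\|R_N+\Delta\,\Sigma_Nf\|_2\|h\|_2+2\|W\|_2\|D_1h\|_2\le C\Big(\frac N{T^{1/2}}+\frac{N^{3/2}}T\Big)=o(T).\tag{9}$$

**Step 4: commutation.** Let $X=sD_1+TD_n$. By (7), $[\tilde V,X]$ equals $sD_2+nTD_{n+1}$ plus a field supported outside $I$, whose coefficients have polynomial size in every $L^q$. Duhamel's formula reads
$$\tilde Ve^X-e^X\tilde V=\int_0^1e^{(1-y)X}[\tilde V,X]e^{yX}\,dy .$$
By the Jacobian bound of Step 2, the field outside $I$ contributes negligibly. So does $\tilde V\tilde\chi$. Since the hierarchy commutes, up to a negligible error,
$$\tilde VU\tau^kg=U\tau^k\big(Vg-2kD_1g+sD_2g+nTD_{n+1}g\big).$$
Average this identity, apply (8) to each of the four terms, and compare with (9). Dividing by $T$ and letting $N\to\infty$ gives
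$$\big|\tfrac12\Lambda(D_2g)+n\Lambda(D_{n+1}g)\big|\le C\eta,$$
where $C$ does not depend on $f$. Now let $\eta\to0$. For $n=1$ this gives $\Lambda(D_2g)=0$, and for $n\ge2$ it gives $\Lambda(D_{n+1}g)=0$. ∎

## Appendix B. Localization estimates

Let $Q_I(j,k)=\sum_i|\psi_i(j)\psi_i(k)|\le1$, where the sum runs over the unit eigenvectors of $J_I$. The next lemma uses the method of Kunz and Souillard (1980). We include the proof because the off-diagonal entries here are random and unbounded.

**Lemma 1.** *Uniformly over finite intervals $I$, $\mathbb EQ_I(j,k)\le Ce^{-c|j-k|}$.*

*Proof.* Let $j<k$, and let $\varphi$ be the standard normal density. Given $E$, define $y_l=p_l-E-a_l^2/y_{l+1}$ recursively from the right end of $I$, where the last term is omitted. An eigenvector with eigenvalue $E$ satisfies $\psi(l)=-a_{l-1}\psi(l-1)/y_l$ for $l>j$.

For almost every $E$, exactly one value of $p_j$ makes $E$ an eigenvalue. This value is $\omega+a_j^2/y_{j+1}$, where $\omega$ depends only on $E$ and the sites to the left of $j$. Since $\partial\lambda_i/\partial p_j=\psi_i(j)^2$, a change of variables gives
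$$\mathbb E\sum_{|\lambda_i|\le D}|\psi_i(j)\psi_i(k)|=\int_{-D}^D\mathbb E\Big\{\varphi\Big(\omega+\frac{a_j^2}{y_{j+1}}\Big)\prod_{l=j+1}^k\frac{a_{l-1}}{|y_l|}\Big\}\,dE .$$

Integrate out $p_k,\dots,p_{j+1}$ in this order. If $y$ has density $h$, then $a^2/y$, weighted by $a/|y|$, has density $W_ah(z)=(a/|z|)h(a^2/z)$. The operator $W_a$ is unitary on $L^2(\mathbb R)$. Passing to the next $y$ applies a reflection, a translation and the operator $H^2$, where $H$ is convolution with the $N(0,1/2)$ density. Reflections and translations commute with $H$, and the Gaussian density at each end supplies one further factor $H$. The integrand is therefore at most $C\varrho^{k-j}$, where $\varrho=\mathbb E\|HW_{a_0}H\|$.

We check that $\|HW_aH\|<1$ for each $a>0$. Otherwise there are $h_n$ with $\|h_n\|\to1$ such that the Fourier transforms of both $h_n$ and $W_ah_n$ concentrate at zero. Both sequences then tend to zero in $L^2[-a,a]$. But $W_a$ maps $L^2(|y|>a)$ isometrically onto $L^2[-a,a]$, so $\|h_n\|\to0$, a contradiction. Hence $\varrho<1$.

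The eigenvalues with $|\lambda_i|>D$ contribute at most $\{(J_I^2)_{jj}\}^{1/2}/D$. Take $D=\varrho^{-(k-j)/2}$. ∎

We also use the estimates of Wegner (1981) and Minami (1996), in the form given by Combes, Germinet and Klein (2009). Add independent standard normals to the diagonal of any deterministic symmetric $n\times n$ matrix. Then the number of eigenvalues in an interval of length $y$ has mean at most $Cny$, and it exceeds one with probability at most $Cn^2y^2$. Conditioning on the $a_j$ shows that $\rho$ has a uniformly bounded density and that
$$\mathbb P(\text{minimal gap of }J_n<y,\ \|J_n\|\le D)\le Cn^2Dy\qquad(y\le1\le D).\tag{10}$$

By (4), $e^{-b_i}\le a_0^2a_N^2Q_{[1,N]}(1,N)^2$. For small $c_0$, Lemma 1 and (10) show that all regularity conditions hold with a factor of two to spare, outside an event of probability $O(N^{-10})$. We take $\chi$ to be a product of one-dimensional cutoffs in the gaps, the $\lambda_i$ and the $b_i$.

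**Lemma 2.** *Let $q<\infty$.*

*(a) If $j,k\in I\subset I'$ and $d=\operatorname{dist}(j,I'\setminus I)$, then $\|(e^{\mathrm itJ_I}-e^{\mathrm itJ_{I'}})_{jk}\|_q\le C|t|e^{-cd}$.*

*(b) Resampling one site changes $\hat\sigma(t)$ by at most $CN^{-1}\log(2+|t|)$ in $L^q$. Moreover,*
$$\|\hat\sigma(t)\|_q\le C\min\{|t|,\ N^{-1/2}\log(2+|t|)\}.\tag{11}$$

*Proof.* We have $|(e^{\mathrm isJ_I})_{jk}|\le Q_I(j,k)$ for all $s$. Part (a) follows from Duhamel's formula for the bonds leaving $I$, together with Lemma 1.

If site $j$ is resampled, the matrix changes by a perturbation $\Xi$ supported on $\{j,j+1\}$. The $k$th diagonal entry of $e^{\mathrm itJ_N}$ then changes by at most
$$\min\big[2,\ |t|\,\|\Xi\|\{Q(k,j)+Q(k,j+1)\}\big].$$
Summing the $L^q$ norms over $k$ proves the first claim in (b). Burkholder's inequality gives the second bound in (11). The first bound follows from $|e^{\mathrm it\lambda}-1|\le|t\lambda|$. ∎

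Put $J^{(R)}=J_{[1-R,N+R]}$ and $J'=J^{(N)}$.

**Lemma 3.** *(a) Let $F$ be conserved, and let $v$ be a bounded $C^1$ function of the block with bounded gradient in $(p,r)$. Then*
$$|\Lambda(X[e^{\mathrm itJ'}]v)|\le C|t|e^{-cN}\|\nabla v\|_\infty .$$
*(b) If $F\perp\mathcal Q$, then $\Lambda(\bar s)=0$ and $|\Lambda(\hat\sigma(t))|\le CN^{-1/2}\log(N+|t|)$.*

*Proof.* For $n<R$, the entries of $(J^{(R)})^n$ and $L^n$ agree on $[0,N+1]^2$. The entries of $L$ have Gaussian tails, so the Taylor remainder $(|t|\|J^{(R)}\|)^R/R!$ has $L^4$ norm at most $(C|t|R^{-1/2})^R$ for $R\ge N$.

By mollification, Proposition 1 applies to $v$. Together with (2), this shows that $\Lambda(X[e^{\mathrm itJ^{(R)}}]v)\to0$ as $R\to\infty$. By Lemma 2(a) and (2), consecutive terms of this sequence differ by at most $CNR^{1/2}|t|e^{-cR}\|\nabla v\|_\infty$. Summing over $R\ge N$ proves (a).

If $F\perp\mathcal Q$, the same Taylor argument gives $\Lambda\{(e^{\mathrm itJ^{(R)}})_{jj}\}\to0$. Telescoping from $R=0$ and using (2), we obtain
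$$|\Lambda\{(e^{\mathrm itJ_N})_{jj}\}|\le CN^{1/2}\min\{1,\ |t|e^{-c\min(j,N-j)}\}.$$
Summing over $j$ proves the bound in (b). The identity $\Lambda(\bar s)=0$ follows from $F\perp r_0$. ∎

Let $\xi_n=\{(\lambda_i,x_i)\}$ be the point configuration computed from $a_0$ and $J_n$.

**Lemma 4.** *The following hold with probability $1-O(N^{-10})$. For $n\in\{m,\ell^4\}$, there is a partial matching between $\xi_n$ and $\xi_N$ that covers all points of either with $x\le n^{4/5}$ and moves points by negligible amounts. Moreover, at most $4m$ points of $\xi_N$ have $\theta_i(x_i)<1$.*

*Proof.* By Lemma 1 and (10), we may assume that $a_0,a_n\le N$, that $J_n$ and $J_N$ have gaps at least $N^{-20}$, and that
$$Q_{[1,n]}(1,n)+\sum_{j>n}Q_{[1,N]}(1,j)\le e^{-cn}.$$
An eigenvector with $x\le n^{4/5}$ has $|\psi(1)|\ge e^{-n^{4/5}}$. If it belongs to $J_N$, its part beyond site $n$ has norm at most $e^{-cn/2}$. If it belongs to $J_n$, then $|\psi(n)|\le e^{-cn/2}$.

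In either case it is an approximate eigenvector of the other matrix, with error at most $2Ne^{-cn/2}$. By the gap bound, the eigenpair lies within $e^{-cn/3}$ of a unique eigenpair of the other matrix, up to sign. The relative change in $\psi(1)$ is negligible, which gives the matching.

Taking $n=m$, the eigenvectors with $x_i<A+1$ have at least half their mass in $[1,m]$. By orthonormality there are at most $2m$ of them. The right end is handled by reflection. ∎

## Appendix C. Proof of Proposition 2

**Step 1: gradients.** We show that, on regular blocks, the gradients of $\lambda_k$, $x_k$ and $S$ in $(p,r)$ are bounded by a power of $N$. Only $x_k$ requires an argument. Choose $j$ with $|\psi_k(j)|\ge N^{-1/2}$, and use
$$|\psi_k(1)|=|\psi_k(j)|\,a_1\cdots a_{j-1}/|\det(\lambda_k-J_{j-1})| .$$
First-order perturbation theory and the gap bound control the gradient of $\log|\psi_k(j)|$. It remains to separate $\lambda_k$ from the spectrum of $J_{j-1}$.

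Let $(y,\phi)$ be an eigenpair of $J_{j-1}$, with the unit vector $\phi$ extended by zero. Then $(J_N-y)\phi=\alpha e_j$ for some $\alpha$. Pairing with $\psi_k$ gives $|\alpha|\le N^{1/2}|\lambda_k-y|$. Since $\phi(j)=0$, the distance from $\phi$ to $\mathbb R\psi_k$ is at least $N^{-1/2}$. Hence
$$N^{-20}N^{-1/2}\le\|(J_N-\lambda_k)\phi\|\le2N^{1/2}|\lambda_k-y|,$$
as required. In particular, the function $v$ in (a) has $\|\nabla v\|_\infty\le N^C$.

**Step 2: a spectrally narrow flow.** Let $\varepsilon=N^{-k}$, where $k\ge21$ is fixed but arbitrary. Put
$$M_E=\varepsilon\operatorname{Im}(J'-E-\mathrm i\varepsilon)^{-1}=\frac\varepsilon2\int e^{-\varepsilon|t|}e^{\mathrm it(J'-E)}\,dt .$$
Choose a smooth $\phi$ supported in $[-1,1]$ with $\int\phi(y)(1+y^2)^{-1}dy=1$. Set $v_E=\phi\{(E-\lambda_i)/\varepsilon\}v$. This function vanishes for $|E|>N+1$.

By Lemma 3(a), $\Lambda(X[M_E]v_E)$ is negligible, uniformly in $E$. Therefore $\Lambda$ is negligible on
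$$\varepsilon^{-1}\!\int X[M_E]v_E\,dE=\int\phi(y)\,X[M]v\,dy-\varepsilon^{-1}v\int\phi'(y)\,X[M]\lambda_i\,dy,\tag{12}$$
where $M=M_{\lambda_i+\varepsilon y}$.

On the support of $v$, (4) gives $\|(J'-\lambda_i)\psi_i\|\le2e^{-A/2}$. Since $\|M\|\le1$, equation (1) yields
$$|X[M]\lambda_i|=2|\psi_i^\top B(J'-\lambda_i)\psi_i|\le CNe^{-A/2}.$$
So the last term in (12) is negligible.

**Step 3: removing the exterior.** Put $z=\lambda_i+\varepsilon y+\mathrm i\varepsilon$ and $G=(J'-z)^{-1}$. Let $G^\circ=(J_N-z)^{-1}$, extended by zero. On $[0,N+1]^2$, the Schur complement formula gives
$$G=G^\circ+\sum_{\alpha,\alpha'\in\{0,N+1\}}G_{\alpha\alpha'}h_\alpha h_{\alpha'}^\top,\qquad h_0=e_0-a_0G^\circ e_1,\quad h_{N+1}=e_{N+1}-a_NG^\circ e_N .$$
On the support of $v$, the gap bound and (4) imply
$$\varepsilon\operatorname{Im}G^\circ=\frac{\psi_i\psi_i^\top}{1+y^2}+O(\varepsilon N^{20}),\qquad\|h_\alpha\|\le2+2(a_0+a_N)N^{20}.$$

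The Ward identity gives $\varepsilon^2|G_{\alpha\alpha'}|^2\le\varepsilon\operatorname{Im}G_{\alpha\alpha}$. The momenta $p_0$ and $p_{N+1}$ are independent of the block, hence of $z$, and $\int\operatorname{Im}G_{\alpha\alpha}\,dp_\alpha=\pi$. Thus
$$\mathbb E\big(\varepsilon^2|G_{\alpha\alpha'}|^2\mid\text{block}\big)\le C\varepsilon .$$
By (5), the first term on the right of (12) differs from $\partial_{x_i}v$ by at most $N^C\varepsilon^{1/2}$ in $L^2$, with $C$ independent of $k$. Both functions depend on at most $3N$ sites. Since $k$ is arbitrary, (2) proves (a).

**Step 4: rerandomization.** Write $Ku-u=\sum_i(K_i-1)u_i$, where $u_i=K_{i-1}\cdots K_1u$. The function
$$(K_i-1)u_i=\theta_i(x_i)\Big\{Z_i^{-1}\!\int\theta_iu_i\,dx_i-u_i\Big\}$$
is supported in $A\le x_i\le b_i-A$, and its integral in $x_i$ is zero. Let $v_i$ be $\chi$ times its primitive in $x_i$ from $-\infty$. Then $v_i$ has the support required in (a).

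Each $K_l$ is a contraction in the supremum norm and commutes with $\partial_{x_j}$ for $j\ne l$. Its derivatives in $(\lambda,S)$ have polynomially bounded operator norm on regular blocks. By the product rule, $v_i$ is tame, uniformly in $i$. Summing (a) over $i$ proves (b). ∎

## Appendix D. Proof of Proposition 3

**Step 1: construction of $u$.** After a shift, $g$ depends on sites $0,\dots,d$. Put $\bar g=\ell^{-1}\sum_{j=1}^\ell\tau^jg$. Then $\bar g=g$ in $\mathcal H$, and $\operatorname{sd}(\bar g)\le C\ell^{-1/2}$.

For a finite configuration $\{(\lambda_i,x_i)\}$ and an index set $U$, define
$$\pi_U=\prod_{i\in U}e^{-x_i}\prod_{i<l,\ i,l\in U}(\lambda_i-\lambda_l)^2,\qquad\Delta_k=\sum_{|U|=k}\pi_U .$$
For the configuration $\xi_n$ and $k\le n$, Heine's formulas for orthogonal polynomials give
$$\Delta_k=\prod_{j=0}^{k-1}a_j^{2(k-j)},\qquad p_1+\dots+p_k=\Delta_k^{-1}\sum_{|U|=k}\pi_U\sum_{i\in U}\lambda_i .\tag{13}$$

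Let $\mathcal W=[-\ell,\ell]\times(-\infty,\ell^3]$. Given any finite configuration $\xi$, keep its points in $\mathcal W$, recover lattice variables from (13) with $k\le2\ell$, and evaluate $\bar g$. Call the result $g^\sharp(\xi)$, and set it to zero if $\Delta_{2\ell}=0$.

To *jitter* a configuration, add independent noise to every coordinate of every point. The noise density $k_\delta$ is a fixed smooth density rescaled to $[-\delta,\delta]$, with $\delta=\ell^{-30}$. Let $u(\xi)$ be the mean of $g^\sharp$ after jittering $\xi$, and put $u=u(\xi_N)$. Then $|u|\le\|g\|_\infty$ and the first derivatives of $u$ are $O(1/\delta)$, so $u$ is tame.

We compare $u(\xi_{\ell^4})$ with $\bar g$. By (10), with probability $1-O(\ell^{-11})$, the gaps of $J_{\ell^4}$ are at least $\ell^{-20}$ and $|p_j|,|r_j|,a_j\le\ell^{1/2}$ for $0\le j\le\ell^4$. On this event, for $k\le2\ell$:

- $\Delta_k\ge\exp(-4\ell^{5/2})$;
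- the terms $\pi_U$ containing a point with $x>\ell^3-1$ sum to at most $\exp(-\ell^3+C\ell^2\log\ell)$, before or after jittering;
- jittering multiplies every other term by $1+O(\ell^{-8})$ and keeps its points in $\mathcal W$.

So the recovered variables differ from the true ones by $O(\ell^{-6})$. It follows that $\|u(\xi_{\ell^4})-\bar g\|_2\le C\ell^{-5}$.

The function $u(\xi)$ ignores points with $x>\ell^3+1$. Lemma 4 therefore gives $\|u(\xi_N)-u(\xi_{\ell^4})\|_2=O(N^{-5})$. These two bounds and (2) prove (a).

**Step 2: the intensity of relocated points.** Put $k_E(\lambda)=k_\delta(E-\lambda)$ and
$$\mu(E)=\sum_ik_E(\lambda_i)/Z_i .$$
Set $\varepsilon=N^{-22}$, and define
$$\gamma(\lambda)=\frac{\mathbb ES}N+2\int\log|\lambda-y+\mathrm i\varepsilon|\,\rho(dy),\qquad\zeta(\lambda)=\bar s+2\int\log|\lambda-y+\mathrm i\varepsilon|\,\sigma(dy).$$
On regular blocks, $Z_i/N=\gamma(\lambda_i)+\zeta(\lambda_i)+O(A/N)$. Since $\rho$ has bounded density, $|\gamma'|\le C\log N$.

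The identity $\log|y+\mathrm i\varepsilon|=\log\varepsilon+\int_0^\infty(1-\cos ty)e^{-\varepsilon t}\,dt/t$ gives
$$\zeta(\lambda)=\bar s-\int e^{\mathrm it\lambda}\hat\sigma(-t)\,e^{-\varepsilon|t|}\frac{dt}{|t|}.\tag{14}$$
By (11), $\sup_\lambda|\zeta(\lambda)|=\tilde O(N^{-1/2})$ in every $L^q$.

Let $\mathcal E$ be the event on which $\chi=1$, the conclusions of Lemma 4 hold, and $\sup|\zeta|\le c_0/4$. Then $\mathbb P(\mathcal E^c)=O(N^{-10})$, because (11) bounds every moment of $N^{1/2}\sup|\zeta|$ by a power of $\log N$. Put $\gamma_+=\max(\gamma,c_0/2)$. On $\mathcal E$, we have $\gamma(\lambda_i)=\gamma_+(\lambda_i)$ for all $i$.

Expanding $N/Z_i$ on $\mathcal E$ gives $\mu=\mu_0+\mu_1+\mu_2$, where
$$\mu_0(E)=\int\frac{k_E}{\gamma_+}\,d\rho,\qquad\mu_1(E)=\int\frac{k_E}{\gamma_+}\,d\sigma-\int\frac{k_E\,\zeta}{\gamma_+^2}\,d\rho,$$
$$\mu_2(E)=-\int\frac{k_E\,\zeta}{\gamma_+^2}\,d\sigma+\tilde O\big(N^{-1}+\sup\zeta^2\big).$$

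Both $k_E/\gamma_+$ and $k_E/\gamma_+^2$ have $H^1$ norm $\tilde O(1)$. By Cauchy–Schwarz, each equals $\int\alpha(t)e^{\mathrm it\lambda}dt$ for some $\alpha$ with $\int|\alpha(t)|\log(2+|t|)\,dt=\tilde O(1)$. Insert these representations and (14).

In $\mu_1$, the part of (14) with $|t|\le1/N$ contributes $\tilde O(N^{-1})$ by (11). The rest is a linear term, which we call $Y_E$. The integral in $\mu_2$ becomes
$$\bar s\int\alpha(t')\hat\sigma(t')\,dt'-\iint\alpha(t')\hat\sigma(t+t')\hat\sigma(-t)\,e^{-\varepsilon|t|}\frac{dt}{|t|}\,dt' .$$
This is $\tilde O(N^{-1})$ in $L^4$, by Hölder's inequality and (11). Thus, uniformly in $E$,
$$\|1_{\mathcal E}\{\mu(E)-\mu_0(E)-Y_E\}\|_4=\tilde O(N^{-1}),\qquad\|Y_E\|_4=\tilde O(N^{-1/2}).\tag{15}$$

**Step 3: Poisson approximation.** Let $\tilde\theta=k_\delta*\theta(\cdot-A)$. For a configuration $\xi$ and an integrable $\mu\ge0$, let $\Psi(\xi,\mu)$ be the mean of $g^\sharp$ on the union of two independent configurations:

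- the points of $\xi$, each kept with probability $1-\theta(x-A)$ and then jittered;
- a Poisson process on $\mathcal W$ with intensity $\mu(E)\tilde\theta(x)\,dE\,dx$.

Work on $\mathcal E$, and consider the configuration obtained by rerandomizing and then jittering. Points that stay near the right end lie outside $\mathcal W$. Each point with $\theta_i(x_i)=1$ lands in $\mathcal W$ independently, with density $k_E(\lambda_i)\tilde\theta(x)/Z_i$. This density has total mass $\tilde O(N^{-1})$.

By Le Cam's inequality, replacing these points by a Poisson process costs at most the sum of the squared masses in total variation, which is $\tilde O(N^{-1})$. The remaining points number at most $4m$. Their total chance of being relocated into $\mathcal W$, and their contribution to the intensity, are both $\tilde O(N^{-1})$. Hence $Ku=\Psi(\xi_N,\mu)+\tilde O(N^{-1})$.

The function $\Psi$ is $O(1/\delta)$-Lipschitz in each point of $\xi$ and ignores points with $x\ge A+1$. By Lemma 4, we may replace $\xi_N$ by $\xi_m$.

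Along a segment of finite intensities, the first derivative of a Poisson expectation is the integrated mean effect of adding one point. The second derivative is the corresponding double integral of second differences (Last and Penrose, 2017, Chapter 19). These differences are bounded by $2\|g\|_\infty$ and $4\|g\|_\infty$. Taylor's formula therefore gives
$$\Psi(\xi_m,\mu)=\Psi_0+\int_{-\ell}^\ell\Psi_1(E)(\mu-\mu_0)(E)\,dE+\tilde O\big(\|\mu-\mu_0\|_{L^1[-\ell,\ell]}^2\big),$$
where $\Psi_0=\Psi(\xi_m,\mu_0)$ and $|\Psi_1|\le C\ell^3$. Since $\mu_0$ is deterministic, both depend only on sites $0,\dots,m$.

Now (15) proves (b) on $\mathcal E$. All terms in (b) are $\tilde O(1)$ in $L^4$, so $\mathcal E^c$ contributes $\tilde O(N^{-2})$ in $L^2$.

**Step 4: the boundary part.** The kernel $K_i$ preserves Lebesgue measure on $[A,b_i-A]$ and fixes the points outside this interval. On the interval, the density (6) is constant up to a factor $1+O(e^{-A})$. By Jensen's inequality,
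$$\mathbb E\{\chi^2(Ku-\mathbb Eu)^2\}\le(1+Ce^{-A})^N\operatorname{Var}(u)\le C/\ell .$$
Since $\mathbb P(\chi\ne1)=O(N^{-10})$, we get $\operatorname{sd}(\chi Ku)\le C\ell^{-1/2}$. Part (c) follows from (b) and (15). ∎

## Appendix E. Proofs of Theorem 1 and Corollary 1

*Proof of Theorem 1.* Let $q$ be $r_0$ or $(L^n)_{00}$. On a large ring, $\Sigma_Nq$ is constant along the flow. By (3) and invariance of the measure, $\langle q,D_1u\rangle=0$ for all $u\in\mathcal A$. So every element of $\mathcal Q$ is conserved. It remains to show that a conserved $F\perp\mathcal Q$ is zero.

We first bound $\Lambda$ on the middle part of Proposition 3(b). Let $|\psi|\le1$ depend on sites $0,\dots,m$. Let $Y$ be $\hat\sigma(t)$, or $\bar s$ with the convention $t=0$. Put $Y'=\mathbb E(Y\mid\text{sites}>m)$ and write
$$\psi Y=(\mathbb E\psi)Y+(\psi-\mathbb E\psi)Y'+(\psi-\mathbb E\psi)(Y-Y').$$

Lemma 3(b) controls the first term. The second term is uncorrelated with its translates by more than $m$, because $\psi-\mathbb E\psi$ is centered and independent of all sites beyond $m$. Its $\mathcal H$ norm is therefore at most $Cm^{1/2}\|Y\|_2$. For the third term, the Efron–Stein inequality and Lemma 2(b) give $\|Y-Y'\|_2\le Cm^{1/2}N^{-1}\log(2+|t|)$, and we apply (2). Altogether,
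$$|\Lambda(\psi Y)|=\tilde O(N^{-1/2})\log(2+|t|).$$
Integrating against the coefficients of $Y_E$ yields $\Lambda\{\int\Psi_1(E)Y_E\,dE\}=\tilde O(N^{-1/2})$.

Now fix a smooth compactly supported local $g$, and take $u$ from Proposition 3. By Propositions 3(a) and 2(b),
$$\Lambda(g)=\Lambda(\chi u)+o(1)=\Lambda(\chi Ku)+o(1).$$
Proposition 3(b,c), inequality (2) and the preceding bound give
$$|\Lambda(g)|\le Cm^{1/2}\ell^{-1/2}+\tilde O(N^{-1/2})+o(1)\le C\ell^{-1/4}+C\ell^{C_0-\kappa/2}+o(1).$$
The exponent $C_0$ does not depend on $\kappa$. Choose $\kappa>2C_0$ and let $\ell\to\infty$ to obtain $\Lambda(g)=0$. Such $g$ are dense in $\mathcal H$, so $F=0$. ∎

*Proof of Corollary 1.* Fix $\eta>0$. By Theorem 1, we can write $f=q+D_1u+e$. Here $q$ is a finite combination of the known densities, $u\in\mathcal A$, and $e$ is local with $\|e\|_{\mathcal H}\le\eta$. In particular, $\|q-\Pi f\|_{\mathcal H}\le\eta$.

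For large $N$, the sum $\Sigma_Nq$ is invariant and $\mathcal I_N$-measurable. The time average of $\Sigma_ND_1u$ has $L^2$ norm at most $2N^{1/2}\|u\|_{\mathcal H}/T$. Its conditional mean given $\mathcal I_N$ is zero, because the flow preserves the measure and fixes $\mathcal I_N$.

Time averaging and conditioning are $L^2$ contractions, and $\|\Sigma_Ne\|_2\le\eta N^{1/2}$ by (3). Both limits follow on letting $\eta\to0$. ∎

## References

Aggarwal, A. (2025a). Asymptotic scattering relation for the Toda lattice. arXiv:2503.08018.

Aggarwal, A. (2025b). Effective velocities in the Toda lattice. arXiv:2503.11407.

Aggarwal, A. and Nicoletti, M. (2026a). Fluctuations for the Toda lattice. arXiv:2604.14346.

Aggarwal, A. and Nicoletti, M. (2026b). Hydrodynamic limit of the Toda lattice. arXiv:2611.23805.

Combes, J.-M., Germinet, F. and Klein, A. (2009). Generalized eigenvalue-counting estimates for the Anderson model. *J. Stat. Phys.* 135.

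Damianou, P. A. (1990). Master symmetries and R-matrices for the Toda lattice. *Lett. Math. Phys.* 20.

Dhar, A., Kundu, A. and Saito, K. (2021). Revisiting the Mazur bound and the Suzuki equality. arXiv:2007.04562.

Doyon, B. (2019). Generalised hydrodynamics of the classical Toda system. arXiv:1902.07624.

Doyon, B. (2022). Hydrodynamic projections and the emergence of linearised Euler equations in one-dimensional isolated systems. *Commun. Math. Phys.* 391.

Flaschka, H. (1974). The Toda lattice. II. Existence of integrals. *Phys. Rev. B* 9.

Klainerman, S. (1985). Uniform decay estimates and the Lorentz invariance of the classical wave equation. *Comm. Pure Appl. Math.* 38.

Kunz, H. and Souillard, B. (1980). Sur le spectre des opérateurs aux différences finies aléatoires. *Commun. Math. Phys.* 78.

Last, G. and Penrose, M. (2017). *Lectures on the Poisson Process.* Cambridge University Press.

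Marchioro, C., Pellegrinotti, A., Pulvirenti, M. and Triolo, L. (1978). Velocity of a perturbation in infinite lattice systems. *J. Stat. Phys.* 19.

Mazur, P. (1969). Non-ergodicity of phase functions in certain systems. *Physica* 43.

Minami, N. (1996). Local fluctuation of the spectrum of a multidimensional Anderson tight binding model. *Commun. Math. Phys.* 177.

Moser, J. (1975). Finitely many mass points on the line under the influence of an exponential potential: an integrable system. *Lecture Notes in Physics* 38.

Spohn, H. (1982). Hydrodynamical theory for equilibrium time correlation functions of hard rods. *Ann. Phys.* 141.

Spohn, H. (2020). Ballistic space-time correlators of the classical Toda lattice. arXiv:1911.10825.

Spohn, H. (2021). Hydrodynamic equations for the Toda lattice. arXiv:2101.06528.

*The Hilbert space of extensive charges in a tight-binding fermion chain.* arXiv:2612.39992.

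Wegner, F. (1981). Bounds on the density of states in disordered systems. *Z. Phys. B* 44.
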